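\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ho}{\hat\omega}

\title{Exceptional times for hierarchical percolation\\ below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long-range percolation on the hierarchical lattice of dimension $d$ and side length $L$, with edge intensities proportional to $\|x-y\|^{-d-\alpha}$. We take $d/3<\alpha<d$, so that the model is below its upper critical dimension. For $L^d$ large, we prove that critical dynamical percolation has exceptional times at which an infinite cluster exists. These times have Hausdorff dimension $(1+o(1))\kappa$, where $\kappa=4\log 2/((d-\alpha)\log L)$. To our knowledge, this is the first nonplanar transitive model in which such times are shown to exist.

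We also show that the exponents of the percolation probability and of the susceptibility are $1-(1+o(1))\kappa$ and $\frac{2\alpha}{d-\alpha}(1-(1+o(1))\kappa)$. In particular they depend on $L$. This gives a negative answer to Hutchcroft's question whether they agree with the exponents of long-range percolation on $\ZZ^d$.
\end{abstract}

\section{Introduction}

In dynamical percolation, introduced by H\"aggstr\"om, Peres and Steif \cite{HPS}, every edge is resampled at the rings of its own Poisson clock. The basic question is whether a critical model without an infinite cluster acquires one at random \emph{exceptional times}. For homogeneous models, the answer is known at two extremes. There are no exceptional times when the percolation probability grows at most linearly above the critical point \cite{HPS}, as it does on $\ZZ^d$ for $d\ge11$ \cite{FH}. There are exceptional times on the triangular lattice, by Schramm and Steif \cite{SS}, and on $\ZZ^2$, by Garban, Pete and Schramm \cite{GPS}. Both proofs depend on planarity. See \cite{Steif} for a survey. As far as we know, the question has been open for every nonplanar transitive model below its upper critical dimension.

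In this paper, we answer it for hierarchical lattices with large blocks. Hutchcroft \cite{H2pt,Hvol} showed that hierarchical percolation has upper critical dimension $3\alpha$, and computed its critical two-point function and volume tail. The behavior \emph{near} the critical point, to which exceptional times are closely tied, has remained unknown when $d<3\alpha$. It is noted in \cite{H2pt} that not even conjectural values of the near-critical exponents are available, and \cite[Problem 4.6]{Hsharp} asks whether they are those of the Euclidean long-range model. We determine them precisely enough to answer this question as well.

\subsection{Model}

For integers $d\ge1$ and $L\ge2$, the \emph{hierarchical lattice} is the group $\bigoplus_{i\ge1}(\ZZ/L\ZZ)^d$. For $x\neq y$, let $h(x,y)=\max\{i: x_i\ne y_i\}$ and $\|x-y\|=L^{h(x,y)}$. A \emph{$k$-block} is a maximal set of points that agree in all coordinates $i>k$. We write $\Lambda_k$ for the $k$-block of the origin $o$. As in \cite{Hvol}, each pair $e=\{x,y\}$ is open, independently, with probability
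\begin{equation}
p_e=1-\ee^{-\beta J_e},\qquad J_e=\sum_{k\ge h(x,y)}L^{-(d+\alpha)k}=\frac{L^{d+\alpha}}{L^{d+\alpha}-1}\|x-y\|^{-d-\alpha}.
\end{equation}
Let $\mathcal C(o)$ be the cluster of the origin, and put
\[
\theta(\beta)=\PP_\beta(|\mathcal C(o)|=\infty),\qquad \chi(\beta)=\E_\beta|\mathcal C(o)|,\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
For $0<\alpha<d$ it is known that $0<\beta_c<\infty$ and $\theta(\beta_c)=0$ \cite{KMT}. The model depends on $(d,L,\alpha)$ only through
\[
N=L^d\qquad\text{and}\qquad a=\alpha/d.
\]
We assume throughout that $a\in(1/3,1)$, and we set
\begin{equation}
\kappa=\frac{4\log2}{(d-\alpha)\log L}.
\end{equation}

\subsection{Exceptional times}

\emph{Critical dynamical percolation} is the stationary process in which $\beta=\beta_c$ and the state of each pair is resampled independently at rate 1. Let $\mathcal T$ be the set of times at which there is an infinite cluster. Our main result is the following.

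\begin{Theorem}[Existence and dimension of exceptional times]\label{thm-dyn}
For every $a\in(1/3,1)$ and $\zeta\in(0,1)$ there is an $N_0=N_0(a,\zeta)$ such that, if $L^d\ge N_0$, then almost surely
\[
(1-\zeta)\kappa\le\dim_{\mathrm H}\mathcal T\le(1+\zeta)\kappa .
\]
In particular, $\mathcal T$ is almost surely nonempty.
\end{Theorem}

\subsection{Near-critical exponents}

The proof also gives two-sided bounds for the static model.

\begin{Theorem}[Percolation probability and susceptibility]\label{thm-exp}
In the setting of Theorem \ref{thm-dyn}, let $\gamma_0=2\alpha/(d-\alpha)$. There are $c,C>0$, depending on $a,\zeta$ and $N$, such that for all small $s>0$,
\begin{align}
c\,s^{1-(1-\zeta)\kappa}&\le\theta(\beta_c+s)\le C s^{1-(1+\zeta)\kappa},\label{eq-theta}\\
c\,s^{-\gamma_0(1-(1+\zeta)\kappa)}&\le\chi(\beta_c-s)\le C s^{-\gamma_0(1-(1-\zeta)\kappa)}.\label{eq-chi}
\end{align}
\end{Theorem}

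\begin{Corollary}[The exponents depend on $L$]\label{cor-nonuniv}
Fix $d$, $\alpha\in(d/3,d)$ and any two numbers $\hat\beta,\hat\gamma$. For all but finitely many $L$, as $s\downarrow0$, the ratio $\log\theta(\beta_c+s)/\log s$ stays bounded away from $\hat\beta$, and $\log\chi(\beta_c-s)/\log(1/s)$ stays bounded away from $\hat\gamma$.
\end{Corollary}

Long-range percolation on $\ZZ^d$ has no parameter $L$. Whatever its two exponents are, each therefore differs from its hierarchical counterpart for all large $L$. This answers the question in \cite[Problem 4.6]{Hsharp} in the negative, for example for $d=1$ and every $\alpha\in(1/3,1)$.

\subsection{Overview of the proofs}

Put
\begin{equation}\label{eq-par}
\eps=N^{-(1-a)/2},\qquad K=\eps^3N=N^{(3a-1)/2},\qquad M=\eps N=K/\eps^2=N^{(1+a)/2}.
\end{equation}
Then $\kappa=\log4/\log(1/\eps)$, and the assumption $1/3<a<1$ says that $\eps\to0$ and $K\to\infty$ as $N\to\infty$.

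The clusters of a $(k+1)$-block are the components of a rank-1 inhomogeneous random graph, whose vertices are the clusters of its $N$ sub-blocks and whose weights are their sizes. We study this graph by the method that Bhamidi, van der Hofstad and van Leeuwaarden \cite{BHL} developed for critical graphs with heavy-tailed weights. Large components are read off from a thinned L\'evy process, in which each vertex makes a single jump proportional to its weight. The remaining components are controlled through branching process bounds on moments of their weights. Here the thinned L\'evy process is a sum of $N$ independent pieces, so it is concentrated. We deduce in Section \ref{sec-step} that, at $\beta_c$, the graph is barely supercritical \emph{at every level}, with a giant component of weight about $\eps N$.

In Section \ref{sec-noise} we compare the configurations at times $0$ and $t$. Let $\eta_k(t)$ be the proportion of connections in a $k$-block that are lost. By deleting one sub-block, we derive a quadratic inequality for the overlap of the two giants. It shows that $\eta_{k+1}(t)$ is at least about $(4/\eps)\eta_k(t)$ when $\eta_k(t)$ is a small multiple of $\eps$. Since $t\mapsto\eta_k(t)$ is concave, this one estimate can be iterated, and level $k$ decorrelates by time about $(\eps/4)^k$.

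The origin belongs to a large cluster at level $k$ with probability about $\eps^k$. Thus about $4^k$ essentially independent trials succeed in unit time. Section \ref{sec-two} turns this into a second moment bound. Section \ref{sec-lin} proves that the factor $4/\eps$ cannot be improved, by differentiating the passage from one level to the next. The theorems are deduced in Section \ref{sec-end}.

\subsection{Discussion}

\paragraph{Earlier bounds.} The volume exponent of \cite{Hvol} and the general inequalities of \cite{AB,Hineq,New1,New2} place the exponent of $\theta$ in $[2\frac{d-\alpha}{d+\alpha},1]$ and that of $\chi$ in $[\frac{4\alpha}{d+\alpha},\gamma_0]$. See also \cite{Htri} for $\alpha$ near $d/3$. By Theorem \ref{thm-exp}, both upper bounds are strict for large $L$ and are attained in the limit $L\to\infty$. Exceptional times owe their existence to this small gap.

\paragraph{Related methods.} The description of the model by iterated multiplicative coalescents \cite{Ald,AL} is from \cite{Hvol}. Cascades of giant components for large $N$ were used by Dawson and Gorostiza \cite{DG} in a supercritical setting. We locate the critical point by nested intervals, as Bleher and Sinai \cite{BS} did for spin systems. The passage from a two-time estimate to exceptional times follows \cite{HPS,SS}. We also use the revealment inequality of \cite{SS}, with an exploration from random vertices as in \cite{Hineq}. That inequality alone gives a two-time bound of order $t^{-2}$, which is not integrable, and we need it only at very high levels. Noise sensitivity of the critical Erd\H{o}s--R\'enyi graph is studied in \cite{LP}. The hierarchical lattices of \cite{ABMT} are recursively substituted graphs, and form a different class of models.

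\paragraph{What remains open.} Our proof needs $L^d$ to be large in terms of $\alpha/d$, and it says nothing about exceptional times on $\ZZ^d$. We bound the upper and lower exponents, but do not show that they coincide. We expect that they do, and that $\dim_{\mathrm H}\mathcal T$ is exactly one minus the exponent of $\theta$, as on the triangular lattice \cite{GPS}.

\paragraph{Conventions.} We fix $a$ and $\zeta$, and take $N$ large. Constants $c,C$ and those implicit in $O(\cdot)$ and $\lesssim$ depend only on $a$ and $\zeta$, while $c_N,C_N$ may also depend on $N$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in all other variables, in particular in the level. We put
\[
\delta=\frac{(1-a)\wedge(3a-1)}{100},\qquad q=\lceil10/\delta\rceil,\qquad r=2q,\qquad\rho_\pm=\frac{4\pm\zeta}{\eps},
\]
so that $K\wedge\eps^{-1}\ge N^{50\delta}$. An event is \emph{overwhelming} if its probability is $1-O(N^{-10})$.

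\section{From one level to the next}\label{sec-step}

\subsection{The rank-1 graph and its exploration}

For each $k\ge1$ and each pair of points in a common $k$-block, place an independent Poisson number of \emph{level-$k$ edges}, with mean $\beta M^{-2k}$. Declaring a pair open when it carries some edge gives our model. A \emph{$k$-cluster} is a component for the edges of level at most $k$. We parametrize by $z=\beta N^{-a}$, and define the \emph{level-$k$ mass} of a set $A$ to be $\sqrt z M^{-k}|A|$. Let $X_k$ be the list of level-$k$ masses of the $k$-clusters in $\Lambda_k$, and let $\mu_k^z$ be its law. Thus $X_0=(\sqrt z)$. All lists below are finite, and all laws on lists have finite support.

Given $N$ lists, form a graph with one vertex $v$ for each entry $y_v$, and join $v,w$ independently with probability $1-\exp(-y_vy_w/N)$. The \emph{output} $Y$ is the list of component weights divided by $M$. Let $\cR\mu$ be the law of the output when the $N$ lists are i.i.d.\ with law $\mu$. Since $M^2=N^{1+a}$, we have
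\[
\mu_{k+1}^z=\cR\mu_k^z .
\]
We write $Y^x$ for the output when the first list is a given list $x$, possibly empty, and the other $N-1$ are i.i.d.\ with law $\mu$. Let $\sigma_p(x)=\sum_ix_i^p$. We denote the largest entry of $Y$ by $Y_1$, and put $D(Y)=\sigma_2(Y)-Y_1^2$.

Given the weights, let $E_v$ be independent exponential variables with rates $y_v$. The thinned L\'evy process of the graph is
\begin{equation}
W(u)=\frac1N\sum_vy_v\one_{\{E_v\le u\}}-u .
\end{equation}
It encodes the components as follows; compare \cite[Section 2]{BHL} and \cite{BDW,Lim}. Let $v$ join a first-in-first-out queue at time $E_v$ and require service time $y_v/N$. During the service of $w$, each vertex $v$ that has not yet arrived does so independently with probability $1-\exp(-y_vy_w/N)$. This is the breadth-first exploration of the graph. Hence the entries of the output are $\eps^{-1}$ times the lengths of the busy periods, which are the excursions of $W$ above its running infimum. At a stopping time at which the queue is empty, the edges among the vertices yet to arrive have their original law.

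We also use a ghost field \cite{AB}. \emph{Mark} each $v$ independently with probability $1-\ee^{-hy_v}$, and let $B(h)$ be the total output mass of the components containing a mark. Starting the queue with workload $h$ shows that
\begin{equation}\label{eq-ghost}
B(h)\overset{d}{=}(U(h)-h)/\eps,\qquad U(h)=\inf\{u:W(u)=-h\}.
\end{equation}

\subsection{Moment bounds}

For a list $x$, let $Z_x(u)=\sum_ix_i\one_{\{E_i\le u\}}$ and $\Phi_x(u)=\E Z_x(u)=\sum_ix_i(1-\ee^{-ux_i})$. Given $Y$, the variable $B(h)$ has the law of $Z_Y(Mh)$. The function $\Phi_x$ is increasing and concave. We measure the size of $x$ by
\[
\omega(x)=\min\{u\ge1:\Phi_x(u)\le u/4\},\qquad\ho(x)=\min\{u\ge1:\Phi_x(u)\le u/8\}.
\]
Both are nondecreasing in each entry, and $\omega\le\ho$. Since $1-\ee^{-t}\ge(1\wedge t)/2$, we have, with $\omega=\omega(x)$,
\begin{equation}\label{eq-om}
\Phi_x(u)\le\frac{u\vee\omega}4,\qquad\sum_ix_i(1\wedge\omega x_i)\le\omega,\qquad\max_ix_i\le\omega,\qquad\sigma_p(x)\le\omega^p\quad(p\ge2),
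\end{equation}
and the same holds for $\ho$. For $u\ge1$ and $m\ge2$, the $m$th absolute central moments of the summands of $Z_x(u)$ add up to at most $\sum_ix_i^m\ee^{-ux_i}(1-\ee^{-ux_i})\le C_m\Phi_x(u)/u\le C_m\omega$. Put $\Xi=|Z_x(u\vee1)-\Phi_x(u\vee1)|$. By Rosenthal's inequality, for all $u>0$,
\begin{equation}\label{eq-Xi}
Z_x(u)\le(u\vee\omega)/4+\Xi,\qquad\E\,\Xi^m\le C_m\omega^{m/2}.
\end{equation}

For $X$ with law $\mu$, write $s_p=\E\sigma_p(X)$. We call $\mu$ \emph{tuned} if
\begin{equation}\label{eq-tuned}
\E\,\omega(X)^r\le200^r,\qquad s_2\in[1+\eps/4,1+\eps],\qquad|s_3-1|\le1/10 .
\end{equation}
Tuned laws form a convex set. For such a law, let $g=2(s_2-1)/(\eps s_3)\in[0.45,2.3]$. Then $\varphi(u)=\E\Phi_X(u)$ satisfies
\begin{equation}\label{eq-phi}
\varphi(u)-u=\tfrac12s_3u(\eps g-u)+O(u^3).
\end{equation}
Let $Z_2(u),\dots,Z_N(u)$ be independent copies of $Z_X(u)$, and let $u_0=\eps K^{-3/4}$. Note that $Nu_0\ge N^{1/4}$. For bounded $u$ we have $\E Z_i(u)^2\le\E[u\sigma_3+u^2\sigma_2^2]\lesssim u$, and $\E Z_i(u)^r\lesssim1$ by \eqref{eq-Xi}. Rosenthal's inequality therefore gives, for bounded $u$,
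\begin{equation}\label{eq-ros}
\PP\Big(\Big|\frac1N\sum_{i=2}^N(Z_i(u)-\varphi(u))\Big|>t\Big)\lesssim\Big(\frac{u\vee u_0}{Nt^2}\Big)^{r/2}.
\end{equation}

\begin{Lemma}[Large inputs are contracted]\label{lem-tail}
Let $\mu$ be tuned, let $x$ be any list, and put $s_0=128\vee N^{-\delta}\omega(x)$. Then
\[
\E[\ho(Y^x)^r;\ \ho(Y^x)>s_0]\lesssim K^{-r/2}.
\]
\end{Lemma}

\begin{proof}
Write $Y=Y^x$. For $s\ge s_0$, put $u=\eps s/16\ge8\eps$ and $h=s/M=16\eps u/K$. If $\ho(Y)>s$, then given $Y$ the variable $B(h)$ has mean $\Phi_Y(s)>s/8$ and variance at most $\Phi_Y(s)/s$. It then exceeds $s/16$ with probability at least $1/2$. By \eqref{eq-ghost},
\[
\PP(\ho(Y)>s)\le2\PP(U(h)>u)\le2\PP(W(u)>-h).
\]
We have $h=o(\eps u)$ and $u\vee\omega(x)\le sN^\delta$. By \eqref{eq-Xi} with $m=3r$, outside an event of probability $O((Ks^3)^{-r/2})$, the contribution of $x$ to $W(u)$ is at most $2s\sqrt K/N=o(\eps u)$.

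Let $\omega_i,\Xi_i$ be the variables in \eqref{eq-Xi} for the $i$th list, $i\geq2$. Fix a constant $u_2$ such that $\E[\omega_i+\Xi_i]\le u_2/4$ for all $u$.

Suppose first that $u\le u_2$. By \eqref{eq-phi}, $u-\varphi(u)\ge u^2/4$ from $8\eps$ up to a small constant. By concavity, $u-\varphi(u)\ge cu^2$ on all of $[8\eps,u_2]$. Now \eqref{eq-ros} with $t=cu^2/2$ gives $\PP(W(u)>-h)\lesssim(Ks^3)^{-r/2}$.

Suppose next that $u>u_2$. Since $Z_i(u)\le u/4+\omega_i+\Xi_i$, the event $W(u)>-h$ forces one of $N^{-1}\sum_i(\Xi_i-\E\Xi_i)$ and $N^{-1}\sum_i(\omega_i-\E\omega_i)$ to exceed $u/8$. The $\Xi_i$ have bounded moments of order $2r$, so the first does so with probability $O((Nu^2)^{-r})=O((Ks^2)^{-r})$. Write $\eps\xi$ for the absolute value of the second. Then $\xi$ does not depend on $s$, and $\E\xi^r\lesssim(N\eps^2)^{-r/2}\le K^{-r/2}$.

In both cases $\PP(\ho(Y)>s)\lesssim(Ks^3)^{-r/2}+\PP(\xi>s/128)$. Integrating over $s$ proves the lemma.
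\end{proof}

\subsection{The barely supercritical giant}

From now on, the ghost field is $h=\eps^2K^{-1/2}$, so that $Mh=\sqrt K$.

\begin{Proposition}[The giant and the other components]\label{prop-giant}
Let $\mu$ be tuned, let $\omega(x)\le N^\delta$, and write $Y=Y^x$.
\begin{itemize}
\item[(a)] With overwhelming probability, $\ho(Y)\le128$, some entry of $Y$ equals $g+o(1)$, and $B(h)=g+o(1)$.
\item[(b)] $\E D(Y)\lesssim1/K$ and $\E[\sigma_2(Y)D(Y)]\le(2g/s_3+o(1))/K$.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) The bound on $\ho$ follows from Lemma \ref{lem-tail}. We claim that, with overwhelming probability,
\begin{equation}\label{eq-walk}
\big|W(u)-\tfrac12s_3u(\eps g-u)\big|\le N^{-\delta}\eps(u\vee u_0)\qquad\text{for all }u\in[0,3\eps].
\end{equation}
The right side is at least $N^{60\delta-1}$, while $Z_x(1)\le N^{2\delta}$ with overwhelming probability by \eqref{eq-Xi}. By \eqref{eq-phi} and \eqref{eq-ros}, the inequality with half the right side fails at a given $u$ with probability $O((N^{-2\delta}K^{1/4})^{-r/2})=O(N^{-5\delta r})$. A union bound over a grid of mesh $1/N$ and the monotonicity of $W(u)+u$ prove the claim.

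Let $u_\pm=\eps(g\pm10N^{-\delta})$. Under \eqref{eq-walk}, we have $W>-h$ on $[0,u_0]$, $W>0$ on $[u_0,u_-]$, and $W(u_+)<-h$. So $U(h)\in[u_-,u_+]$. Likewise, the first time $\tau\ge u_0$ at which the queue is empty lies in $[u_-,u_+]$. The busy period containing $u_0$ therefore has length $\eps(g+o(1))$. This proves (a).

(b) Put $\nu=N^{-1}\sum_vy_v^2\one_{\{E_v>\tau\}}$ and $\nu_3=N^{-1}\sum_vy_v^3$. When $\tau\ge u_-$, we bound $\nu$ by replacing $\tau$ with $u_-$. The list $x$ contributes at most $N^{2\delta}$ to the sum. The other lists contribute i.i.d.\ terms with bounded moments of order $r/2$ and with mean $s_2-u_-s_3+O(\eps^2)$. Since $N\eps^2\ge N^{100\delta}$, Rosenthal's inequality shows that, with overwhelming probability,
\begin{equation}\label{eq-nu}
\tau\in[u_-,u_+],\qquad\nu\le1-\tfrac12\eps gs_3+O(N^{-\delta}\eps),\qquad\nu_3\le2 .
\end{equation}
Condition on the weights and on the exploration up to $\tau$, and assume \eqref{eq-nu}. The weight $T_v$ of the component of a remaining vertex $v$ is dominated by the total weight of a mixed Poisson branching process. As in \cite[Lemma 2.3]{BHL},
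\[
\E T_v\le\frac{y_v}{1-\nu},\qquad\E T_v^2\le\frac{y_v^2}{(1-\nu)^2}+\frac{y_v\nu_3}{(1-\nu)^3}.
\]
Multiply by $y_v$ and sum. With $\sum'$ running over the components found after $\tau$, we get
\[
\E{\sum}'Y_i^2\le\frac N{M^2(1-\nu)}\le\frac{2+o(1)}{gs_3K},\qquad\E{\sum}'Y_i^3\lesssim\frac N{M^3\eps^3}=K^{-2}.
\]
The BK inequality gives $\E\sum'_{i\ne j}Y_i^2Y_j^2\le(\E\sum'Y_i^2)^2$, as in \cite[Lemma 6.2]{BHL}. Hence
\[
\E\Big({\sum}'Y_i^2\Big)^{3/2}\le\E{\sum}'Y_i^3+\E\Big({\sum_{i\ne j}}'Y_i^2Y_j^2\Big)^{3/4}\lesssim K^{-3/2}.
\]
The components completed before $u_0$ contribute at most $(u_0/\eps)^2=K^{-3/2}$ to $\sigma_2(Y)$. Let $D^*$ be the sum of $Y_i^2$ over all components except the one being explored at time $u_0$. We have shown that
\[
\E D^*\le\frac{2+o(1)}{gs_3K},\qquad\E(D^*)^{3/2}\lesssim K^{-3/2}.
\]
Moreover, $D(Y)\le D^*$ and $\sigma_2(Y)=g^2+o(1)+D^*$. When $\ho(Y)\le128$, it follows that $\sigma_2D\le(g^2+o(1))D^*+C(D^*)^{3/2}$. By Lemma \ref{lem-tail} and Cauchy--Schwarz, the excluded events contribute $O(N^{-5})$ to both expectations in (b).
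\end{proof}

If the first list also has law $\mu$, then it satisfies $\omega\le N^\delta$ with overwhelming probability. Lemma \ref{lem-tail} and Proposition \ref{prop-giant} thus give, for $\mu$ tuned and $Y$ with law $\cR\mu$,
\begin{equation}\label{eq-R}
\E\,\omega(Y)^r\le128^r+o(1),\qquad\E D(Y)\lesssim1/K,\qquad\E\sigma_p(Y)=g^p+o(1)\quad(p=2,3).
\end{equation}

\subsection{Nested critical windows}

The function $f_k(z)=\E\sigma_2(X_k)$ is continuous and strictly increasing, from $0$ to $\infty$. Define
\[
I_k=[z_k^-,z_k^+]=\{z:f_k(z)\in[1+\eps/4,1+\eps]\}.
\]

\begin{Lemma}[Nested windows]\label{lem-nest}
For $z\in I_k$, the law $\mu_k^z$ is tuned and has $s_3=1+o(1)$. Moreover, $I_{k+1}\subset I_k$ and $f_{k+1}(z_k^-)\le1/3$. For $z\in I_{k+1}$, the law $\mu_k^z$ satisfies
\begin{equation}\label{eq-bal}
g=1+o(1),\qquad s_3=1+o(1),\qquad s_2=1+(\tfrac12+o(1))\eps .
\end{equation}
\end{Lemma}

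\begin{proof}
The first statement is clear for $k=0$. Assume it for $k$. By \eqref{eq-R}, $f_{k+1}(z_k^-)=1/4+o(1)$ and $f_{k+1}(z_k^+)=4+o(1)$, so $I_{k+1}\subset I_k$. For $z\in I_{k+1}$, \eqref{eq-R} with $p=2$ forces $g=1+o(1)$, which gives \eqref{eq-bal}. The other estimates in \eqref{eq-R} now give the first statement for $k+1$. The errors do not accumulate, because \eqref{eq-R} is uniform over tuned laws.
\end{proof}

Fix $z_*\in\bigcap_kI_k$ and put $\beta_*=z_*N^a$. We show in Section \ref{sec-end} that $\beta_*=\beta_c$.

\section{Amplification of noise}\label{sec-noise}

Until Section \ref{sec-end}, we use the \emph{Poisson dynamics} on the multigraph. Level-$k$ edges appear on each eligible pair at rate $\beta M^{-2k}$, and every edge disappears at rate 1. The edge counts are independent reversible chains with spectral gap 1. We denote the semigroup by $T_t$.

If $S,S'$ are sets of possible edges, and $|\cdot|$ denotes total intensity, then there is no edge in $S$ at time $0$ and none in $S'$ at time $t$ with probability $\exp(-|S|-|S'|+\ee^{-t}|S\cap S'|)$. Put $\lambda=|S|$, $\lambda'=|S'|$ and $\bar\lambda=|S\cap S'|$. The probability that $S$ contains an edge at time $0$ and $S'$ contains one at time $t$ is then at most
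\begin{align}
1-\ee^{-\lambda}-\ee^{-\lambda'}+\ee^{-\lambda-\lambda'+\bar\lambda}
&=\bar\lambda+\lambda\lambda'-\bar\lambda(\lambda+\lambda')+\tfrac12\bar\lambda^2+O((\lambda+\lambda')^3),\label{eq-both1}\\
1-\ee^{-\lambda}-\ee^{-\lambda'}+\ee^{-\lambda-\lambda'+\bar\lambda}
&\le\bar\lambda+\lambda\lambda'.\label{eq-both2}
\end{align}

Let $F_{xy}$ be the indicator that $x$ and $y$ lie in the same $k$-cluster, and define
\begin{equation}
\eta_k(t)=zM^{-2k}\sum_{x,y\in\Lambda_k}\langle F_{xy},(1-T_t)F_{xy}\rangle .
\end{equation}
By the spectral theorem, $\eta_k$ is continuous, nondecreasing and concave, with $\eta_k(0)=0$.

Consider the step from level $k$ to level $k+1$. Mark each point of $\Lambda_{k+1}$ independently with probability $1-\exp(-h\sqrt zM^{-k})$, using the same marks at both times. Let $\cG$ be the union of the $(k+1)$-clusters in $\Lambda_{k+1}$ that contain a mark at time $0$. Let $\cG_-\subset\cG$ be defined in the same way after deleting $\Lambda_k$. We call the graph on $\Lambda_{k+1}\setminus\Lambda_k$ formed by the edges of level at most $k+1$ the \emph{exterior}. Primes denote the corresponding objects at time $t$. Let $Q$ and $Q_-$ be the level-$(k+1)$ masses of $\cG\cap\cG'$ and $\cG_-\cap\cG_-'$.

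For $\vartheta>0$, let $Q_\vartheta\in(0,1)$ be the smaller root of
\[
P_\vartheta(x)=1-(\tfrac32+\vartheta)x+\tfrac12x^2 .
\]
The other root exceeds 2, and $Q_\vartheta=1-2\vartheta+O(\vartheta^2)$. We fix $\vartheta=\vartheta(\zeta)\in(0,1/4)$ so that $1-Q_\vartheta^2>(4-\zeta)\vartheta$.

\begin{Proposition}[Overlap of the two giants]\label{prop-noise}
Let $z\in I_{k+1}$ and $t>0$.
\begin{itemize}
\item[(a)] If $\eta_k(t)=\vartheta\eps$, then $\eta_{k+1}(t)\ge(4-\zeta)\vartheta$.
\item[(b)] If $\eta_k(t)\ge2\vartheta$, then $\E Q_-\lesssim\eps$ and $\E[Q_-(Q_-\wedge1)]=o(\eps)$.
\end{itemize}
\end{Proposition}

\begin{proof}
We express the overlap through the contribution of the single block $\Lambda_k$, and then compute that contribution from the exterior.

\emph{Step 1: the effect of deleting a block.} The output of the exterior has the law of $Y^\varnothing$. Let $B_-$ be the level-$(k+1)$ mass of $\cG_-$, and let $S$ be the sum of the squared level-$(k+1)$ masses of the unmarked exterior components. Since $y^2\ee^{-\sqrt Ky}\le1/K$, Proposition \ref{prop-giant}(b) gives $\E S\lesssim1/K$. Let $\cH_-$ be the overwhelming event, given by Proposition \ref{prop-giant}(a), that $B_-,B_-'=1+o(1)$ and $S,S'\le128^2$. Let $\cH$ be the overwhelming event that, in addition, $\omega(X_k)\vee\omega(X_k')\le N^\delta$.

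Condition on the exterior, its marks and the $k$-clusters of $\Lambda_k$, at both times, and assume $\cH$. Write $\sigma_2=\sigma_2(X_k)$. Call a $k$-cluster of $\Lambda_k$ a \emph{source} if it is marked or has an edge to $\cG_-$. A cluster of mass $y$ is a source with probability at most $y(h+\eps B_-)\le2\eps y$. Call two $k$-clusters of $\Lambda_k$ \emph{linked} if they are adjacent, or adjacent to a common unmarked exterior component. For masses $y,\tilde y$ the expected number of links is at most $py\tilde y$, where $p=N^{-1}+\eps^2S$. On $\cH$ we have $p\sigma_2\le1/2$.

Every $k$-cluster in $\cG\cap\Lambda_k$ is joined to a source by a self-avoiding chain of links. The expected level-$k$ mass of those joined by a chain of $l$ links is at most $2\eps p^l\sigma_2^{l+1}$. Let $R$ be the level-$k$ mass of the $k$-clusters in $\cG\cap\Lambda_k$ that have no edge to $\cG_-$. Let $\Delta$ be the level-$(k+1)$ mass of $\cG\setminus\cG_-$. Summing over chains, and for $\Delta$ also over one further edge to an unmarked exterior component, we obtain
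\begin{equation}\label{eq-err}
\E[R;\cH]\lesssim h+\eps^3=o(\eps^2),\qquad\E[\Delta;\cH]\lesssim\eps(M^{-1}+\eps\E S)\lesssim\eps^2/K .
\end{equation}
The same bounds hold at time $t$, and $0\le Q-Q_-\le\Delta+\Delta'$.

\emph{Step 2: a self-consistent inequality.} Let $V$ be the level-$k$ mass of $\cG\cap\cG'\cap\Lambda_k$. Let $V_0$ be the level-$k$ mass of the set of points of $\Lambda_k$ whose $k$-cluster has an edge to $\cG_-$ at time $0$ and to $\cG'_-$ at time $t$. Then $V\le V_0+R+R'$. Let $\psi:[0,\infty)\to[0,1]$ be 1-Lipschitz. The $N$ sub-blocks are exchangeable and $M/N=\eps$, so
\[
\eps\E[Q\psi(Q)]=\E[V\psi(Q)].
\]
We have $V\le MQ$, and $\E Q^2\le\E B(h)^2\lesssim K$ by \eqref{eq-Xi} and \eqref{eq-R}. So the complement of $\cH$ contributes $O(N^{-3})=o(\eps^2)$ to either side. On $\cH$,
\[
|Q\psi(Q)-Q_-\psi(Q_-)|\le3(\Delta+\Delta'),\qquad V_0|\psi(Q)-\psi(Q_-)|\le N^\delta(\Delta+\Delta')+V_0\one_{\{V_0>N^\delta\}}.
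\]
Also, on $\cH_-$ the variable $V_0$ is stochastically dominated by $Z_{X_k}(1)$, whose $r$th moment is bounded. Together with \eqref{eq-err}, this yields
\begin{equation}\label{eq-cav}
\eps\E[Q_-\psi(Q_-);\cH_-]\le\E[V_0\psi(Q_-);\cH_-]+o(\eps^2).
\end{equation}

For a point of $\Lambda_k$, let $y$ and $y'$ be the masses of its $k$-clusters at the two times, and let $\bar y$ be the mass of their intersection. Under the conditioning of Step 1, the probability that this point counts in $V_0$ is bounded by \eqref{eq-both1} and \eqref{eq-both2}, with
\[
\lambda=\eps yB_-,\qquad\lambda'=\eps y'B'_-,\qquad\bar\lambda=\eps\bar yQ_- .
\]
Let $\int$ denote integration over $\Lambda_k$ against level-$k$ mass. Then $\E\int\bar y=s_2-\eta_k(t)$ and $\E\int(y+y')^3\lesssim1$. Each of $\E\int yy'$, $\E\int y\bar y$ and $\E\int y'\bar y$ lies between $\E\int\bar y^2$ and $s_3$. These integrals are independent of the exterior.

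\emph{Step 3: proof of (a).} By \eqref{eq-om} and Cauchy--Schwarz,
\[
0\le s_3-\E\int\bar y^2\le2\E\Big[\omega(X_k)\int(y-\bar y)\Big]\lesssim\eta_k(t)^{1/2}=o(1).
\]
So all four quadratic integrals have mean $1+o(1)$. By \eqref{eq-bal}, $\E\int\bar y=1+(\frac12-\vartheta+o(1))\eps$. Inserting \eqref{eq-both1} into \eqref{eq-cav} and dividing by $\eps^2$ gives
\[
\E[\psi(Q_-)P_\vartheta(Q_-);\cH_-]\ge-o(1).
\]
Take $\psi(x)=(x-Q_\vartheta)_+\wedge1$. On $\cH_-$ we have $Q_-\le3/2$, and $P_\vartheta(x)\le-(x-Q_\vartheta)/4$ on $[Q_\vartheta,3/2]$. Hence $(Q_--Q_\vartheta)_+\to0$ in probability. By \eqref{eq-err}, the same holds for $Q$.

Now consider the common refinement of the partitions of $\Lambda_{k+1}$ into $(k+1)$-clusters at the two times. The sum of its squared masses has mean $f_{k+1}(z)-\eta_{k+1}(t)$. It is at most $Q^2$ plus the squared masses of the unmarked clusters at the two times, and the latter have total mean $O(1/K)$ by \eqref{eq-R}. It is also at most $\sigma_2(X_{k+1})$, which is uniformly integrable. Therefore $\eta_{k+1}(t)\ge1-Q_\vartheta^2-o(1)$, which proves (a).

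\emph{Step 4: proof of (b).} Here $\E\int\bar y\le1-\vartheta$. Inserting \eqref{eq-both2} into \eqref{eq-cav} gives
\[
\vartheta\,\E[Q_-\psi(Q_-);\cH_-]\le2\eps\E\psi(Q_-)+o(\eps).
\]
As in Step 2, the complement of $\cH_-$ is negligible. Take first $\psi=1$, and then $\psi(x)=x\wedge1$.
\end{proof}

\begin{Corollary}[Decorrelation times and window widths]\label{cor-times}
Let $k\ge1$ and $z\in I_k$. There is a $t_k\le\rho_-^{1-k}$ with $\eta_k(t_k)=\vartheta\eps$. Moreover, $z_k^+-z_k^-\le C_N\rho_-^{-k}$.
\end{Corollary}

\begin{proof}
Let $z\in I_1$, and let $p$ be the probability that two given points of $\Lambda_1$ lie in the same 1-cluster. From $f_1(z)=zM^{-2}(N+N(N-1)p)$ we get $p=O(\eps^2)$ and $\eta_1(\infty)=1-o(1)$. The spectral gap gives $\eta_1(t)\ge(1-\ee^{-t})\eta_1(\infty)$, so we may take $t_1\le1$. Given $t_k$ and $z\in I_{k+1}$, concavity and Proposition \ref{prop-noise}(a) yield
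\[
\eta_{k+1}(t_k/\rho_-)\ge\eta_{k+1}(t_k)/\rho_-\ge\vartheta\eps .
\]
So we may take $t_{k+1}\le t_k/\rho_-$.

The Dirichlet form of the Poisson dynamics is $\cE(F)=\sum_e\lambda_e\E(\nabla_eF)^2$, where $\lambda_e$ is the intensity of the possible edge $e$, and $\nabla_eF$ is the change in $F$ on adding it. For an increasing indicator, Russo's formula gives $\cE(F)=\beta\,\partial_\beta\E F$. Hence $zf_k'(z)\ge\eta_k'(0)\ge\vartheta\eps/t_k$ throughout $I_k$, which bounds the length of $I_k$.
\end{proof}

\section{A two-time estimate for the cluster of the origin}\label{sec-two}

In this section $z=z_*$, and we put $b=1-(1-\zeta)\kappa<1$.

\begin{Proposition}[Integrable correlations]\label{prop-two}
There are functions $H_n\ge0$ of the edges of level at most $n$ in $\Lambda_n$ such that $\E H_n=1$, $H_n=0$ unless $|\mathcal C(o)|\ge M^n/2$, and
\[
\langle H_n,T_tH_n\rangle\le C_N\,(t^{-b}\vee1)\qquad\text{for all $n$ and all $t>0$.}
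\]
\end{Proposition}

We need the following form of the revealment inequality of Schramm and Steif \cite{SS}. We repeat their argument, since our coordinates are Poisson edge counts.

\begin{Lemma}[Revealment]\label{lem-SS}
Let $F,F'$ be indicator functions of finitely many edge counts. Suppose that a randomized algorithm queries each count with probability at most $p$, and returns a value in $\{0,1\}$ that differs from $F$ with probability at most $p'$. Then
\[
\langle F,T_tF'\rangle\le\E F\,\E F'+\sqrt p/t+\sqrt{p'}.
\]
\end{Lemma}

\begin{proof}
Let $\mathcal J$ be the queried set, and let $\mathcal F$ be generated by the randomness of the algorithm and the queried values. Write the Efron--Stein decomposition of $G=T_tF'-\E F'$ as $\sum_{S\neq\varnothing}G_S$, and put $G_l=\sum_{|S|=l}G_S$. Given $\mathcal F$, the components of degree $l$ of $G_l$, as a function of the other coordinates, are the $G_S$ with $S\cap\mathcal J=\varnothing$. Thus
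\[
\|G_l\|_2^2\ge\|\E[G_l\mid\mathcal F]\|_2^2+\sum_{|S|=l}\PP(S\cap\mathcal J=\varnothing)\|G_S\|_2^2,
\]
and so $\|\E[G_l\mid\mathcal F]\|_2^2\le pl\|G_l\|_2^2$. The spectral gap gives $\sum_l\ee^{2tl}\|G_l\|_2^2\le1$. By Cauchy--Schwarz, $\|\E[G\mid\mathcal F]\|_2\le(p\sum_ll\ee^{-2tl})^{1/2}\le\sqrt p/t$. Finally, replacing $F$ by the $\mathcal F$-measurable output changes $\E[FG]$ by at most $\sqrt{p'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-two}]
By Proposition \ref{prop-giant} and \eqref{eq-bal}, we can choose $m=1-o(1)$, with $m\leq 1$, such that at every level $j$ the exterior in $\Lambda_{j+1}$ has a component of level-$(j+1)$ mass at least $m$ with probability $1-o(1)$. Let $\mathcal U_j$ be the union of all such components, and let $B_j$ be its mass. Then $B_j\to1$ in probability, uniformly in $j$, and $\E B_j^4\lesssim1$.

Let $n_j=\lceil mM^j/\sqrt z\rceil$, so that $n_0=1$ and $n_j\ge M^j/2$. A set of $n_j$ points has level-$j$ mass $m_j=1+o(1)$. We define sets $A_j\subset\Lambda_j\cap\mathcal C(o)$, each empty or of size $n_j$. Start with $A_0=\{o\}$. If a level-$(j+1)$ edge joins $A_j$ to $\mathcal U_j$, let $A_{j+1}$ consist of the first $n_{j+1}$ points, in a fixed order, of the components of $\mathcal U_j$ so reached. Otherwise let $A_{j+1}=\varnothing$.

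The set $A_j$ depends only on edges of level at most $j$ in $\Lambda_j$, and the next step uses none of these. Given any nonempty value of $A_j$, that step succeeds with probability
\[
\pi_j=\E[1-\ee^{-\eps m_jB_j}]=(1+o(1))\eps .
\]
We take $H_n=\one_{\{A_n\ne\varnothing\}}/\prod_{j<n}\pi_j$. Let $w_j$ be the probability that $A_j$ and $A_j'$ are both nonempty. Then $\langle H_n,T_tH_n\rangle=w_n/\prod_{j<n}\pi_j^2$. This is nonincreasing in $t$, so assume $t\le1$. Let $k\ge2$ be minimal with $\rho_-^{2-k}\le t$. We treat three ranges of levels.

\emph{Levels $j<k$.} We use the trivial bound $w_{j+1}\le\pi_jw_j$.

\emph{Levels $k\le j<5k$.} Here $t\ge t_{j-1}$, so $\eta_j(t)\ge2\vartheta$ by Proposition \ref{prop-noise}(a). Let $\hat Q$ be the level-$(j+1)$ mass of $\mathcal U_j\cap\mathcal U_j'$. Some component of $\mathcal U_j$ or $\mathcal U'_j$ is unmarked with probability only $O(\ee^{-\sqrt K/2})$, and otherwise $\hat Q\le Q_-$. Proposition \ref{prop-noise}(b) therefore gives
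\[
\E\hat Q\le C_1\eps,\qquad\E[\hat Q(\hat Q\wedge2)]=o(\eps),\qquad\E[B_jB_j'(\hat Q\wedge2)]=o(1),
\]
where the last bound follows from the first by Cauchy--Schwarz. Let $O_j\le2$ be the level-$j$ mass of $A_j\cap A_j'$, and put $v_j=\E O_j\le 2w_j$. By \eqref{eq-both2}, given nonempty $A_j,A_j'$ and the exterior, both steps succeed with probability at most $\eps^2m_j^2B_jB_j'+\eps O_j\hat Q$. Also $O_{j+1}\le\hat Q\wedge2$. Since the exterior is independent of $(A_j,A_j')$,
\[
w_{j+1}\le\eps^2\big((1+o(1))w_j+C_1v_j\big),\qquad v_{j+1}\le o(\eps^2)(w_j+v_j).
\]
So $w_j+C_1v_j$ is multiplied by at most $(1+o(1))\pi_j^2$ at each of these levels.

\emph{Levels $j\ge5k$.} Given $A_j$ and $A_j'$, let $F$ and $F'$ be the indicators of success from these two sets. To compute $F$, select each point of the exterior independently with probability $\eps^{-j/2}M^{-j-1}$. Explore the exterior components of the selected points, and then query the level-$(j+1)$ edges between these components and $A_j$. A given component of $\mathcal U_j$ is missed with probability at most $\exp(-\eps^{-j/2}/2)\lesssim\eps^{j/2}$, and this bounds the error probability. The $(j+1)$-cluster of a point has mean size $O((\eps M)^{j+1})$, because $f_{j+1}(z)\le2$. Hence each count is queried with probability $O(\eps^{j/2})$. By Lemma \ref{lem-SS},
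\[
w_{j+1}\le\pi_j^2\,(1+C\eps^{j/4-2}/t)\,w_j .
\]
Since $1/t\le(4/\eps)^k\le\eps^{-5k/4}$, the product of the correction factors is at most $C_N$.

Combining the three ranges gives $\langle H_n,T_tH_n\rangle\le C_N((1+o(1))/\eps)^k$. Finally, $k\le3+\log(1/t)/\log\rho_-$, and
\[
\frac{\log(1/\eps)+o(1)}{\log\rho_-}=1-\frac{\log(4-\zeta)+o(1)}{\log(1/\eps)}\le b .\qedhere
\]
\end{proof}

\section{A lower bound on the width of the windows}\label{sec-lin}

In this section we prove the counterpart of Corollary \ref{cor-times}.

\begin{Proposition}[The windows are not too narrow]\label{prop-width}
For all $k$, we have $|z_k^\pm-z_*|\ge c_N\rho_+^{-k}$.
\end{Proposition}

We compare laws through smooth test functions. A function $F$ of finite lists of nonnegative numbers is \emph{admissible} if it is symmetric, is unchanged by appending zeros, vanishes at $\varnothing$, is $C^4$ on each closed orthant, and satisfies $\partial_jF=0$ on $\{x_j=0\}$. Let
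\[
\|F\|=\sup\big\{|\partial_{j_1}\cdots\partial_{j_l}F(x)|\,\omega(x)^{-q-l}\ :\ x,\ 0\le l\le4,\ j_1,\dots,j_l\big\}.
\]
For example, $\|\sigma_2\|\le2$. Let $\cB$ be the convex hull of the laws $\mu_k^z$ with $k\ge0$ and $z\in I_{k+1}$. Its elements are tuned and satisfy \eqref{eq-bal}. For $\mu\in\cB$, put $G(x)=\E F(Y^x)$ and $\cL_\mu F=N(G-G(\varnothing))$. If $\mu^{(s)}=(1-s)\mu+s\tilde\mu$, then the symmetry between the $N$ lists gives
\begin{equation}\label{eq-interp}
\int F\,d(\cR\tilde\mu-\cR\mu)=\int_0^1\!\int\cL_{\mu^{(s)}}F\,d(\tilde\mu-\mu)\,ds .
\end{equation}

\begin{Lemma}[The linearized step]\label{lem-lin}
Let $\mu\in\cB$, and let $F$ be admissible with $\|F\|\le2$. Then $\cL_\mu F=\mathsf A\sigma_2+\tilde F$, where $|\mathsf A|\lesssim1/\eps$, and $\tilde F$ is admissible with $\|\tilde F\|\lesssim1$. If $F=\sigma_2$, then $|\mathsf A|\le(4+o(1))/\eps$.
\end{Lemma}

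\begin{proof}
\emph{Step 1: derivatives of $G$.} Regard $f=F(Y^x)$ as a function of the graph and the weights. Russo's formula reads
\begin{equation}\label{eq-russo}
\partial_jG=\E\,\partial_{x_j}f+\E\sum_{v\ne j}\frac{y_v}N\nabla_{jv}f ,
\end{equation}
where $\partial_{x_j}$ acts with the graph held fixed. If $x_j=0$, then $j$ is isolated and both terms vanish. So $\cL_\mu F$ is admissible.

Fix $j_1,\dots,j_l$ with $l\le4$, and call these vertices \emph{tagged}. Iterating \eqref{eq-russo} writes $\partial_{j_1}\cdots\partial_{j_l}G$ as the expectation of a bounded number of terms. In each term, $f$ is acted on by $n_1$ operators $\partial_{x_j}$, by $n_2$ operators $N^{-1}\nabla_{jj'}$ with $j,j'$ tagged, and by $n_3$ operators $\sum_v(y_v/N)\nabla_{jv}$, where $n_1+2n_2+n_3=l$. In the last kind, group the vertices $v$ by their component, which we call the \emph{target}. A target of output mass $Y_i$ has coefficient at most $\eps Y_i$.

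Call a target \emph{free} if it is used only once and contains no tagged vertex. Adding the edge to a free target transfers the mass $Y_i$ from one argument of $F$ to another. For any set $I$ of free targets, the iterated difference over $I$ is therefore an integral of derivatives of $F$ over $\prod_{i\in I}[0,Y_i]$. We bound the other differences by the triangle inequality.

Write $\ho=\ho(Y^x)$. Each list $\tilde Y$ at which $F$ is evaluated arises from $Y^x$ by redistributing mass among at most eight entries. So $\Phi_{\tilde Y}\le\Phi_{Y^x}+8\ho$, and $\omega(\tilde Y)\le64\ho$. For given targets, the iterated difference is thus at most
\begin{equation}\label{eq-diff}
C\,\ho^{\,q}(\ho/M)^{n_1}\prod_{i\text{ free}}(1\wedge\ho Y_i).
\end{equation}
We now sum over targets using \eqref{eq-om}. A free target contributes $\sum_i\eps Y_i(1\wedge\ho Y_i)\le\eps\ho$. A target used $p\ge2$ times contributes $\eps^p\sigma_p\le(\eps\ho)^p$. There are at most four targets containing a tagged vertex, and each use of one contributes at most $\eps\ho$. Hence each term is at most
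\begin{equation}\label{eq-crude}
C\,\ho^{\,q+l}M^{-n_1}N^{-n_2}\eps^{n_3}.
\end{equation}

\emph{Step 2: the coefficient $\mathsf A$.} Let $\mathsf A=\frac N2G''(0)$, where $G$ is restricted to lists with one entry, and let $\tilde F=\cL_\mu F-\mathsf A\sigma_2$. By \eqref{eq-crude} and Lemma \ref{lem-tail}, the terms with $n_1\ge1$ contribute $O(1)$ to $\mathsf A$. The tagged vertex has weight zero. So, with $Y=Y^\varnothing$, and with $Y^{(ii')}$ obtained by merging the entries $i$ and $i'$,
\[
\mathsf A=\tfrac12N\eps^2\,\E\sum_{i\ne i'}Y_iY_{i'}\big(F(Y^{(ii')})-F(Y)\big)+O(1).
\]
By \eqref{eq-diff}, the difference is $O(\ho^{\,q+2}Y_iY_{i'})$, and for $F=\sigma_2$ it equals $2Y_iY_{i'}$. Moreover, $\sum_{i\ne i'}Y_i^2Y_{i'}^2\le2\sigma_2(Y)D(Y)$ and $N\eps^2=K/\eps$. Both bounds on $\mathsf A$ now follow from Proposition \ref{prop-giant}(b), with Lemma \ref{lem-tail} covering the event $\ho>128$.

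\emph{Step 3: large lists.} Let $\omega(x)>N^\delta$. By \eqref{eq-crude} and Lemma \ref{lem-tail}, every derivative of $\cL_\mu F$ of order $0\le l\le4$ is $O(N(N^{-\delta}\omega(x))^{q+l})$. Those of $\mathsf A\sigma_2$ are $O(\omega(x)^2/\eps)$. Both are $O(\omega(x)^{q+l})$, since $\delta q\ge10$.

\emph{Step 4: third and fourth derivatives at small lists.} Let $\omega(x)\le N^\delta$ and $l\in\{3,4\}$. We claim that
\begin{equation}\label{eq-34}
|\partial_{j_1}\cdots\partial_{j_l}G(x)|\lesssim\omega(x)\eps^3/K=\omega(x)/N .
\end{equation}
By Lemma \ref{lem-tail} we may restrict to $\ho\le128$. Since $1/M=\eps^2/K$ and $1/N=\eps^3/K$, the bound \eqref{eq-crude} suffices when $n_1+n_2\ge1$. It remains to treat $n_3=l$.

Delete the tagged vertices, and let $D_0$ be the value of $D$ for the resulting graph. Proposition \ref{prop-giant} applies to this graph, so $\E D_0\lesssim1/K$. Call a component of the full graph \emph{small} unless it contains the largest component of the reduced graph. Let $T$ be the total output mass of the small components that contain a tagged vertex. Summing over the edges at the tagged vertices gives
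\[
\E T\le4\omega(x)(M^{-1}+\eps\E D_0)\lesssim\omega(x)/K .
\]
There are three cases. If some target is small and has no tagged vertex, then the sum over that target carries at least two factors $Y_i$, by \eqref{eq-diff} or because the target is repeated. These choices contribute $O(\eps^lD_0)$. If some target is small and has a tagged vertex, then its coefficient gives the bound $O(\eps^lT)$. If no target is small, then the added edges move a mass of at most $T$, so the iterated difference is $O(T)$ and the contribution is again $O(\eps^lT)$. Taking expectations proves \eqref{eq-34}.

\emph{Step 5: lower derivatives at small lists.} Let $\omega=\omega(x)\le N^\delta$. By \eqref{eq-34}, the third and fourth derivatives of $\tilde F$ are $O(\omega)$ at all lists that are entrywise at most $x$. For $i\ne j$, both $\partial_i\partial_j\tilde F$ and $\partial_i\partial_j^2\tilde F$ vanish on $\{x_i=0\}$. Thus $|\partial_i\partial_j\tilde F|\lesssim\omega^2$, and setting $x_i$ to zero changes $\partial_j^2\tilde F$ by $O(\omega x_i^2)$. By the choice of $\mathsf A$, $\partial_j^2\tilde F(0)=0$. Therefore $|\partial_j^2\tilde F|\lesssim\omega(x_j+\sigma_2(x))\lesssim\omega^3$. Two more integrations give $|\partial_j\tilde F|\lesssim\omega^3x_j$ and $|\tilde F|\lesssim\omega^3\sigma_2(x)\le\omega^5$. Hence $\|\tilde F\|\lesssim1$.
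\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-width}]
Let $z=z_k^\pm$. Put $e_j=|f_j(z)-f_j(z_*)|$, and let $d_j$ be the supremum of $|\int F\,d(\mu_j^z-\mu_j^{z_*})|$ over admissible $F$ with $\|F\|\le1$. For $j<k$, both laws are in $\cB$. By \eqref{eq-interp} and Lemma \ref{lem-lin},
\[
e_{j+1}\le(4+o(1))e_j/\eps+Cd_j,\qquad d_{j+1}\le C(e_j/\eps+d_j).
\]
So $e_j+\sqrt\eps\,d_j$ grows by a factor of at most $\rho_+$ at each step. Initially it is $O(|z-z_*|)$. On the other hand, $e_k\ge\eps/5$, because $f_k(z_*)=1+(\frac12+o(1))\eps$ by \eqref{eq-bal}.
\end{proof}

\section{Proofs of Theorems \ref{thm-dyn} and \ref{thm-exp}}\label{sec-end}

We first return to the resampling dynamics, at $\beta=\beta_*$. Let $\bar T_t$ and $\bar\cE$ be its semigroup and Dirichlet form. Let $\bar H_n$ be the conditional expectation of $H_n$ given the set of open pairs in $\Lambda_n$. It has mean 1 and vanishes unless $|\mathcal C(o)|\ge M^n/2$.

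For a function $F$ of the open pairs, the term of a pair $e$ has weight $\beta J_e(1-p_e)$ in $\cE(F)$ and weight $p_e(1-p_e)$ in $\bar\cE(F)$. Since $\beta J_e\le1$, we have $\cE(F)\le2\bar\cE(F)$. Using $\ee^{-x}\le(1+x)^{-1}$ and the variational formula for the resolvent, we get
\begin{equation}\label{eq-two}
\begin{split}
\langle\bar H_n,\bar T_t\bar H_n\rangle&\le\sup_F\big\{2\langle H_n,F\rangle-\|F\|_2^2-t\bar\cE(F)\big\}\\
&\le\int_0^\infty\ee^{-s}\langle H_n,T_{st/2}H_n\rangle\,ds\le C_Nt^{-b}\qquad(0<t\le1).
\end{split}
\end{equation}
Here the supremum is over functions of the open pairs in $\Lambda_n$, and the last step uses Proposition \ref{prop-two} and $b<1$.

A pair $e$ is closed throughout $[0,s]$ with probability $(1-p_e)\ee^{-sp_e}\ge\ee^{-(1+s)\beta_*J_e}$. So the pairs that are open at some time in $[0,s]$ are dominated by percolation at $(1+s)\beta_*$. In particular, they form a locally finite graph.

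\begin{proof}[Proof of Theorem \ref{thm-exp}]
\emph{Lower bound on $\theta$.} For $s\le1$, the integral of $\bar H_n$ along the dynamics over $[0,s]$ has mean $s$. By \eqref{eq-two}, its second moment is at most $C_Ns^{2-b}$. It is therefore positive with probability at least $c_Ns^b$. Using the domination above and letting $n\to\infty$, we obtain
\begin{equation}\label{eq-low}
\theta((1+s)\beta_*)\ge c_Ns^b .
\end{equation}

\emph{Upper bound on $\theta$.} The edges of level greater than $k$ at a given point have total intensity at most $R_k=2zN^{-ak}$. Let $z\in I_k$, write $\theta=\theta(zN^a)$, and let $A$ be the $k$-cluster of $o$. If $\mathcal C(o)$ is infinite, then an edge of level greater than $k$ joins $A$ to an infinite cluster of the graph with $A$ removed. Given $A$, each point lies in such a cluster with probability at most $\theta$. By Jensen's inequality, $\theta\le\E[1-\exp(-R_k\theta|A|)]$. Multiply by the total mass $\ell=\sqrt z\,\eps^{-k}$ of $\Lambda_k$. Transitivity and \eqref{eq-om} give
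\[
\ell\theta\le\E\Phi_{X_k}(2\ell\theta)\le\ell\theta/2+50 .
\]
Hence $\theta\le100\eps^k$ on $I_k$. In particular $\theta(\beta_*)=0$, and with \eqref{eq-low} this shows that $\beta_*=\beta_c$.

For large $N$ we have
\begin{equation}\label{eq-exps}
1-(1+\zeta)\kappa\le\frac{\log(1/\eps)}{\log\rho_+}\le\frac{\log(1/\eps)}{\log\rho_-}\le1-(1-\zeta)\kappa .
\end{equation}
By Corollary \ref{cor-times}, $z_k^\pm\to z_*$. If $z\in[z_{k+1}^+,z_k^+]$, then $\theta\le100\eps^k$, while $z-z_*\ge c_N\rho_+^{-k}$ by Proposition \ref{prop-width}. Together with \eqref{eq-low} and \eqref{eq-exps}, this proves \eqref{eq-theta}.

\emph{The susceptibility.} The $k$-cluster of $o$ has mean size $\chi_k=f_k(z)N^{ak}/z$. Splitting a self-avoiding path at its edges of level greater than $k$, and applying the BK inequality, gives
\[
\chi_k\le\chi\le\chi_k\sum_{n\ge0}(R_k\chi_k)^n=\chi_k\sum_{n\ge0}(2f_k(z))^n .
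\]
At $z=z_k^-$, use the lower bound at level $k$ and the upper bound at level $k+1$, where $f_{k+1}\le1/3$. By monotonicity, $c_NN^{ak}\le\chi\le C_NN^{ak}$ for $z\in[z_k^-,z_{k+1}^-]$. For such $z$, Corollary \ref{cor-times} and Proposition \ref{prop-width} give
\[
c_N\rho_+^{-k}\le z_*-z\le C_N\rho_-^{-k}.
\]
Since $N^a=\eps^{-\gamma_0}$, \eqref{eq-chi} follows from \eqref{eq-exps}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-nonuniv}]
Take $\zeta=1/2$. For large $L$, all limit points of the first ratio lie in $[1-3\kappa/2,1-\kappa/2]$, and those of the second lie in $\gamma_0$ times this interval. These intervals do not contain 1, and they shrink to 1 as $L\to\infty$. So a given number belongs to only finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dyn}]
The dynamics is ergodic under time shifts, so $\dim_{\mathrm H}\mathcal T$ is almost surely constant. Let $\mathcal T_o$ be the set of $t\in[0,1]$ at which $\mathcal C(o)$ is infinite.

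Divide $[0,1]$ into $n$ equal intervals. By the domination above and \eqref{eq-theta}, the expected number that meet $\mathcal T_o$ is at most $n\theta((1+1/n)\beta_c)\le C_Nn^{(1+\zeta)\kappa}$. So $\dim_{\mathrm H}\mathcal T_o\le(1+\zeta)\kappa$ almost surely. A countable union over points and unit time intervals gives the upper bound.

For the lower bound, fix $0<s<1-b$. Let $\mathfrak m_n$ be the random measure on $[0,1]$ whose density at $t$ is $\bar H_n$ evaluated at time $t$. Its total mass has mean 1. By \eqref{eq-two}, the second moment of this mass and the expected energy
\[
\E\iint|t-t'|^{-s}\,\mathfrak m_n(dt)\,\mathfrak m_n(dt')
\]
are bounded in $n$. By the Paley--Zygmund and Markov inequalities and Fatou's lemma, with positive probability there is a subsequence along which the mass is at least $1/2$ and the energy is bounded. A further subsequence converges weakly to a nonzero measure $\mathfrak m$ of finite energy. For every $l$, this measure is supported on the closure of the set of times at which $|\mathcal C(o)|\ge l$.

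Only countably many times see a pair change its state, and $\mathfrak m$ has no atoms. If $\mathcal C(o)$ is finite at any other time $t$, then by local finiteness it is constant near $t$, so $t$ is outside the support of $\mathfrak m$. Thus $\mathfrak m$ is carried by $\mathcal T_o$. By Frostman's criterion, $\dim_{\mathrm H}\mathcal T\ge s$ with positive probability, and hence almost surely. Letting $s\uparrow1-b=(1-\zeta)\kappa$ completes the proof.
\end{proof}

\end{document}
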